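# The Bollobás–Erdős–Tuza conjecture on hitting maximum independent sets is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ we construct arbitrarily large $n$-vertex graphs with independence number at least $(1/2-\varepsilon)n$ in which every set meeting all maximum independent sets has size $\Omega_\varepsilon(n)$. This disproves a conjecture of Bollobás, Erdős and Tuza, and the constant $1/2$ is best possible. The best previous lower bound was of order $\sqrt n$. We also disprove the conjectures on random induced subgraphs that Alon, Friedgut, Kalai and Kindler proposed as a route to Levine's hat conjecture.

## 1. Introduction

Let $h(G)$ be the least size of a vertex set meeting every maximum independent set of $G$. Equivalently, it is the least number of vertices whose deletion lowers the independence number $\alpha(G)$. In the early 1990s, Bollobás, Erdős and Tuza conjectured that $h(G)=o(n)$ for $n$-vertex graphs with $\alpha(G)=\Omega(n)$; see [7, p. 224] and [2, Conjecture 4.1].

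The following was known.

* Hajnal's theorem [10] gives $h(G)=1$ if $\alpha(G)>n/2$. Applying it after deleting one vertex gives $h(G)\le2$ if $\alpha(G)\ge n/2$.
* Alon [1], see also [2], constructed graphs with $\alpha(G)>n/4$ and $h(G)>\sqrt n/2$. This remained the largest known order of growth [5]. He also proved $h(G)=O(\sqrt{n\log n})$ for regular graphs with $\alpha(G)\ge(1/4+\varepsilon)n$.
* The conjecture holds for several graph classes, including graphs with no induced $K_{s,t}$ [4]. Bai, Chang and Yan [3] showed that it is equivalent to its restriction to dense regular graphs.

We show that the conjecture fails at every density below $1/2$.

**Theorem 1.** For every $\varepsilon>0$ there are $c,C>0$ and graphs $G$ with arbitrarily many vertices $n$ such that
$$\alpha(G)\ge(1/2-\varepsilon)n,\qquad h(G)\ge cn,\qquad \chi(G)\le C.$$

Alon, Friedgut, Kalai and Kindler [2, Conjecture 2.9] conjectured that if $\alpha(G)\ge\beta n$, then passing to a uniformly random induced subgraph lowers the expected independence number by $\Omega_\beta(n)$. They proved this for $\beta>1/4$. They also showed that a stronger form, their Conjecture 2.8, implies Levine's hat conjecture. Both of these graph conjectures are false.

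**Corollary 2.** There are $\beta>0$ and arbitrarily large $n$-vertex graphs $G$ with $\alpha(G)\ge\beta n$ such that a uniformly random vertex subset contains a maximum independent set of $G$ with probability $1-\exp(-\Omega(n))$.

Section 8 gives a short, separate disproof of their monotone hat conjecture. We do not settle Levine's conjecture itself, or the variant of the Bollobás–Erdős–Tuza problem in which all *maximal* independent sets are assumed large [5].

**Outline.** We first build a constraint system, the *machine*. It can give up any small set of damaged pieces of a graph and collect a bonus that exactly compensates for them, but it can never make a profit. Iterating it gives graphs that tolerate random deletions at a constant rate. We then reduce the failure probability to $\exp(-\Omega(n))$, which forces $h(G)=\Omega(n)$. For this we superimpose many independently wired versions of the construction on the same vertices, so that the edges of the unused versions are harmless.

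The machine uses the majority idea of Upfal and Wigderson [12]. The superposition adapts the Ruzsa–Szemerédi graphs of Fischer et al. [8]. The overall iteration is in the spirit of Dinur's gap amplification [6].

Logarithms are to base 2. For a sum $\Sigma$ of independent indicators with mean at most $\mu$, we use
$$\Pr(\Sigma\ge x)\le(3\mu/x)^x.\tag{1}$$

## 2. The machine

Let $b$ be sufficiently large. We are given:

* a set $Z$ of $b$ *positions*;
* a set $X=\{0,\dots,M-1\}$ of *variables*, where $b^{100}\le M\le2^{(\log b)^{1.1}}$;
* a set $\{0,1\}^t$ of *modes*, and at most $b^{3/2}$ Boolean functions of the mode, called *tests*;
* $r$ maps $F_e:X\times\{0,1\}^t\to X$, each a permutation of $X$ for every fixed mode.

Assume that $t$, $r$ and the Boolean circuit sizes of the individual tests and maps are at most $(\log b)^{10}$. Put $f=\lfloor M/b^{12}\rfloor$, and fix an integer $W$ with $fb^3\le W\le M/b^2$.

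A machine specifies a set $X_0\subseteq X$ of *machine variables*, some of which are *sources*. Variables outside $X_0$ are *plain*. Put $w(x)=2$ for sources and $w(x)=3$ otherwise, and write $w(A)=\sum_{x\in A}w(x)$.

A *literal* is a pair $(x,s)$ with $x\in X_0$ and state $s\in\{0,1,2\}$. An *object* is a variable, a literal, or a pair $(e,u)$ in which $e$ indexes one of the maps and $u\in X$. The machine also specifies:

* a symmetric *conflict* relation on literals, in which different literals of one variable conflict;
* a set $\mathrm{Lit}(\phi)$ of literals for each test $\phi$;
* a set $\mathrm{Sig}(o,z)$ of literals for each object $o$ and position $z$.

An *assignment* is a conflict-free set of literals, which are called *true*. A source $x$ is *active* if $(x,1)$ or $(x,2)$ is true. A *hole* is a non-source machine variable with no true literal. An object $o$ is *hit at $z$* if $\mathrm{Sig}(o,z)$ contains a true literal. It is *killed* if it is hit at every position.

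**Lemma 3.** There is a machine with $|X_0|\le Wb^2$ and at most $fb^3$ sources that has the following properties.

**(a)** Each literal occurs in the sets $\mathrm{Sig}(o,z)$ for at most one value of $z$.

**(b)** Suppose an assignment has fewer than $W$ holes and kills no true literal. Then there are a mode $\tau$ and a set $K\subseteq X$ such that:

* $\mathrm{Lit}(\phi)$ contains a true literal whenever $\phi(\tau)$ holds;
* for each $x\in K$, the objects $x$ and $(e,F_e(x,\tau))$, for all $e$, are killed;
* the number of active sources is at most $w(K)$ plus the number of holes outside $K$.

**(c)** For every mode $\tau$ and every $E\subseteq X$ with $|E|\le f$, there is an assignment giving a state to exactly the variables of $X_0\setminus E$, such that:

* $\mathrm{Lit}(\phi)$ contains a true literal only if $\phi(\tau)$ holds;
* exactly $w(E)$ sources are active;
* each true literal, and each object $x$ or $(e,F_e(x,\tau))$ with $x\notin E$, is hit at no more than $b^{1/30}$ positions.

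**Proof.** Call a quantity *small* if it is at most $b^{o(1)}$, uniformly in the given data. Put $\ell=3\lceil\log M\rceil$. Choose $L$ with $3f\le2^{L-1}<6f$, and put $s_i=2^{L-i}$ for $1\le i\le L$.

*Expanders.* We use a theorem of Guruswami, Umans and Vadhan [9, Theorem 3.3]. For a prime power $q$ and positive integers $d,\mu$, there is a map
$$\Gamma:\mathbb F_q^\ell\times\mathbb F_q\to\mathbb F_q^{\mu+1}$$
such that $|\Gamma(A\times\mathbb F_q)|\ge(q-\ell d\mu)|A|$ whenever $|A|\le d^\mu$. The first coordinate of $\Gamma(\xi,y)$ is the *seed* $y$. The map has circuits of size polynomial in $\ell,\mu,\log d,\log q$.

Take $d=2^{\lceil\sqrt\ell\rceil}$, and let $q$ be the least power of two with $q\ge16L\ell^2d$. Both are small. For each $i$, take the least $\mu\ge1$ with $d^\mu\ge s_i$, so that $\mu\le\sqrt\ell+1$. This gives a map $\Gamma_i$ with codomain $O_i$ of size at most $s_ib^{o(1)}$, such that
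$$|\Gamma_i(A\times\mathbb F_q)|\ge\Bigl(1-\frac1{16L}\Bigr)q|A|\qquad\text{if }|A|\le s_i.\tag{2}$$

Call $y$ *private* for $\xi\in A$ if no other $\xi'\in A$ has $\Gamma_i(\xi',y)=\Gamma_i(\xi,y)$. By (2), at most $q|A|/(8L)$ pairs $(\xi,y)$ are not private. So all but at most $|A|/(4L)$ elements of $A$ have more than $q/2$ private seeds.

*Targets.* There are three kinds of *target*:

* *claims* $(x,\iota)$, with $x\in X$ and $1\le\iota\le w(x)$;
* triples $(e,u,\iota)$, with $u\in X$ and $1\le\iota\le3$;
* *locks* $(i,o)$, with $o\in O_i$.

Encode targets as distinct $\ell$-bit strings by writing out their kind and entries. Fix a prime $Q\in[b,2b]$ and regard $Z$ as a subset of $\mathbb F_Q$. Let $\xi(z)$ be the value at $z$ of the polynomial whose coefficients are the bits of $\xi$. Distinct targets agree at fewer than $\ell$ positions.

*Networks.* Let $g_i$ be the least power of two with $g_i\ge|O_i|+s_i$. Level $i$ consists of $\lceil4f/s_i\rceil$ disjoint copies of the following acyclic network.

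The network starts with $g_i$ *roots*. These are followed by $q$ *lock stages*, indexed by $\mathbb F_q$, and then by $1+r+(i-1)(q/2+1)$ *target stages*. Each stage has $g_i$ *stations*: one for each element of $O_i$, and the rest *spare*. In a target stage, each station is followed by its own directed path, whose nodes are indexed by $Z\times\mathbb F_Q$.

Connect the roots to the first stage, and the ends of each stage to the stations of the next, by Beneš networks. A Beneš network has $g_i$ inputs, $g_i$ outputs, $O(g_i\log g_i)$ nodes, and in- and out-degrees at most two. It realizes every bijection from inputs to outputs by vertex-disjoint paths [11, §3.2].

*Itineraries.* An *itinerary* at level $i$ in mode $\tau$ consists of a claim $c=(x,\iota)$, sets $Y_1,\dots,Y_i\subseteq\mathbb F_q$ of size $q/2+1$, a station in every stage, and a target for every target stage. We require:

* In lock stage $y$, the station is $\Gamma_i(c,y)$ if $y\in Y_i$, and is spare otherwise.
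* The targets, in a fixed order, are $c$, the triples $(e,F_e(x,\tau),\iota)$, and the locks $(j,\Gamma_j(c,y))$ with $j<i$ and $y\in Y_j$.
* In a stage with target $\xi$, the station lies in $\Gamma_i(\xi,\mathbb F_q)$.

We make the sources an initial segment of $X$, so that $w$ is easy to compute. Itineraries then have small length and can be checked by small circuits.

*Variables and rules.* A condition checked by a circuit of size $S$ can be enforced by $O(S)$ auxiliary variables and pairwise conflicts. To do so, convert the circuit to a 3-CNF with a variable for each wire. Give each clause a three-state variable that names one of its terms and conflicts with the states falsifying that term. States for the original variables then extend to all auxiliary variables without conflict exactly when the condition holds.

The *control* consists of variables storing a mode, the index of a selected copy at each level, and the value of each test. Rules enforce that the test values are correct. Replace every control variable, including the auxiliary ones, by $W$ replicas that inherit all its conflicts, including those introduced below. Let $\mathrm{Lit}(\phi)$ consist of the replica literals asserting that $\phi$ holds.

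Each root has its own source. Each node has a register that can hold an itinerary, and a *pointer* variable. Pointer state 0 means *idle*. States 1 and 2 mean *busy* and, except at sinks, designate its out-neighbours (the same one twice if there is only one). Each path node indexed by $(z,y)\in Z\times\mathbb F_Q$ also has a *signal* variable, whose state 1 means *on*. Impose these rules:

1. If a source is active, its root is busy, lies in the selected copy, and holds an itinerary for the control's mode.
2. If a node points to another, the latter is busy and has the same register contents.
3. A busy station is the one prescribed by its register.
4. The signal at $(z,y)$ is on exactly when its node is busy and the target $\xi$ that its register prescribes for that stage satisfies $\xi(z)=y$.

The *unit* of a node consists of its register, pointer, signal and auxiliary variables. The auxiliary variables of rule 1 belong to the root, and those of rule 2 to the receiving node. Sources belong to no unit. Every unit has small size.

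The *entry literals* of a node are the pointer literals designating it or, for a root, the two active literals of its source. Make the entry literals of each node conflict pairwise.

*Signal sets.* For a target $\xi$, let $\mathrm{Sig}(\xi,z)$ consist of the on-literals at the nodes $(z,\xi(z))$ that follow stations in $\Gamma_i(\xi,\mathbb F_q)$, over all levels $i$, all copies and all target stages. Attach targets to objects as follows.

* A claim on $x$ is attached to $x$ and to its literals. If $x$ belongs to a unit, the claim is also attached to the entry literals of that node.
* A triple $(e,u,\iota)$ is attached to $(e,u)$.
* A lock $(i,o)$ is attached to the entry literals of station $o$ in the lock stage indexed by the first coordinate of $o$, in every copy at level $i$.

The signal set of an object at $z$ is the union of $\mathrm{Sig}(\xi,z)$ over its attached targets $\xi$. Each object has a small number of attached targets.

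Property (a) is immediate. The networks use at most $fb^{2+o(1)}$ variables, including sources, and the control uses at most $Wb^{3/2+o(1)}$. This gives the size bounds.

*Proof of (b).* Every control variable has an assigned replica. Choose one for each. Their states define a mode $\tau$ and give the correct test values.

Call a unit *broken* if it contains a hole. From each active source, follow the pointers until reaching a broken unit or passing through a sink. In the second case call the path *complete*. These paths are vertex-disjoint, because each node has at most one true entry literal.

By rules 1–4, a complete path lies in a selected copy and follows an itinerary for $\tau$. It therefore kills every object attached to a target of that itinerary.

Different complete paths have different claims. Indeed, suppose paths at levels $j\le i$ have the same claim $c$. Their sets $Y_j$ share a seed $y$. If $j=i$, both visit the same station, which is impossible. If $j<i$, the level-$i$ path kills the entry literals of the station $\Gamma_j(c,y)$ in lock stage $y$. But the level-$j$ path enters that station through a true literal, a contradiction.

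Let $K$ be the set of variables claimed by complete paths. The required objects are killed, and there are at most $w(K)$ complete paths. The other paths end in distinct broken units. Such a unit contains no variable of $K$, since otherwise its true entry literal would be killed. So it contains a hole outside $K$. This proves (b).

*Proof of (c).* Let $C_1$ be the set of the $w(E)\le s_1$ claims on variables in $E$. Suppose that the set $C_i$ of claims not served before level $i$ has size at most $s_i$.

All but at most $s_i/4$ of these claims have, for every $j\le i$, more than $q/2$ seeds that are private in $C_i$ for $\Gamma_j$. For each such claim, choose the sets $Y_j$ from these seeds. In any one target stage, the resulting targets are distinct. By (2) and Hall's theorem, they can be given distinct stations. The stations in each lock stage can also be chosen distinct.

Select a copy containing at most $s_i/4$ variables of $E$, counting sources. Route the itineraries in it along disjoint paths, and discard each path whose source or units meet $E$. The remaining paths *serve* their claims. Thus $|C_{i+1}|\le s_i/2$, and $C_{L+1}$ is empty.

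Set the control according to $\tau$ and the selected copies. Activate exactly the serving paths, and leave all other nodes and sources idle. All rules hold, so this extends to an assignment of every machine variable. Now remove the states of the variables in $E$. Exactly $w(E)$ sources are active.

Call a target *requested* if it occurs in a serving itinerary. No object listed in (c) has a requested target attached to it. For claims and triples, this holds because the serving paths avoid $E$ and each $F_e(\cdot,\tau)$ is injective. For locks, it holds because a non-spare lock station visited at level $i$ is private in $C_i$, and $C_i$ contains every claim served later.

Finally, let $\xi$ be a target that is not requested. At each level and target stage, at most $q$ busy stations contribute to its signal sets. Each carries a target different from $\xi$, so it contributes at fewer than $\ell$ positions. Hence every object listed in (c) is hit at a small number of positions. ∎

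## 3. Turning variables into graphs

From now on, all graphs are properly coloured with colours $1,\dots,b_0$, where $b_0$ is a large constant. To *join* two vertex sets means to add all edges between them whose ends have different colours. This preserves the colouring. If $A$ is joined to $A'$ and an independent set contains vertices of two colours in $A$, then it misses $A'$.

Let $H$ be an $n$-vertex graph whose vertex set is partitioned into a *pool* $P$ and $N$ *blocks*. The blocks are copies of one coloured graph on the vertex set $Z$, whose colour classes have equal size. Thus every block vertex has a position. Assume that $a=\alpha(H)\ge n/4$ and $|P|\le n/100$.

A *bank* is a copy of the $N$ blocks. A *slot* consists of one copy of $P$ and one or three banks, each of which forms a copy of $H$ with that pool. Given a machine, the *cell* of a variable $x$ consists of three slots:

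* If $x$ is plain, each slot has one bank.
* If $x$ is a non-source machine variable, each slot has three banks, one for each state.
* If $x$ is a source, two slots have three banks, one for each state. The third, the *bonus slot*, has one bank. The entire bonus slot is joined to the two banks of state 0.

Let $V(x)$ be the union of the banks of $x$, and $V(x,s)$ the union of those of state $s$. To *wire* the cells:

* join $V(\lambda)$ to $V(\lambda')$ whenever the literals $\lambda,\lambda'$ conflict;
* for $\lambda\in\mathrm{Sig}(o,z)$, join $V(\lambda)$ to the vertices of $V(o)$ in position $z$.

Edges of the second kind are *signal edges*. The sets $V(e,u)$ will be defined when they are needed.

Given an independent set $I$, declare $\lambda$ true if $I\cap V(\lambda)$ has at least two colours. This is an assignment. Moreover, $I$ misses $V(o)$ whenever $o$ is killed, so no true literal is killed. We claim that
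$$|I\cap\mathrm{cell}(x)|\le a\bigl(w(x)+\mathbf 1_{x\text{ active}}-\mathbf 1_{x\text{ a hole}}\bigr).\tag{3}$$

If $x$ is plain or assigned, then $I$ meets at most one bank in each slot, so each slot contributes at most $a$. A source in state 0 has an empty bonus slot. If $x$ is an unassigned machine variable, each three-bank slot contributes at most $3n/b_0+|P|\le a/2$. These observations prove (3).

## 4. A tower of graphs

### The base graph

Let $g$ be large and put $m=g^4$. Start with $m^2$ disjoint edges $x_{ij}y_{ij}$, for $i,j\in[m]$. Add $g$ *row registers* and $g$ *column registers*. Each register is a complete multipartite graph with parts of size $g$, and it has $g+1$ parts with each label in $[m]$.

Make equally labelled parts of different row registers completely adjacent, and do the same for columns. Make each row part labelled $i$ adjacent to all $x_{ij}$. Make each column part labelled $j$ adjacent to all $y_{ij}$. Call this graph $B_0$. It has $b_0=2g^8+O(g^7)$ vertices. Give each vertex its own colour.

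An independent set meeting $r$ row registers and $s$ column registers has size at most
$$m^2-rs+g(r+s)\le m^2+g^2.$$
This size is attained after any $g$ deletions. Choose $g$ rows and $g$ columns whose product contains the indices of all deleted vertices $x_{ij},y_{ij}$. Take intact parts with these labels, one in each register, and one available vertex from each edge outside the product.

Consequently $h(B_0)>g\ge b_0^{1/10}$, and $\alpha(B_0)/b_0\to1/2$ as $g\to\infty$. Fix $g$ large in terms of $\varepsilon$. We may assume $\varepsilon\le1/4$.

### The recursive step

Given $B_k$, put $b=b_k=|V(B_k)|$. Apply Lemma 3 with $M=b^{100}$, $f=b^{88}$, $W=b^{91}$, one mode, and no tests or maps. Let $B_{k+1}$ consist of the wired cells for $H=B_k$, viewed as one block with an empty pool.

Its vertex set is partitioned into between $3b^{100}$ and $4b^{100}$ copies of $B_k$, called its *subcopies*. All but a fraction at most $3b^{-7}$ of them belong to plain cells. These *plain subcopies* are induced and pairwise nonadjacent. Hence, for all $k$,
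$$3b_k^{101}\le b_{k+1}\le4b_k^{101},\qquad \alpha(B_k)\ge(1/2-\varepsilon/2)b_k.\tag{4}$$

We also have
$$\alpha(B_{k+1})\le w(X)\alpha(B_k).\tag{5}$$
If an independent set has at least $W$ holes, this follows by summing (3), since there are at most $W$ sources. Otherwise, Lemma 3(b) gives a set $K$ whose cells are empty, and we sum (3) over $X\setminus K$.

For $j\le k$, each vertex of $B_k$ lies in one of the nested copies of $B_j$. This defines a projection $\pi_j:V(B_k)\to V(B_j)$. Give each fibre of $\pi_j$ the cost $b_j^{-1/10}$. The *cost* of a subset of $V(B_k)$ is the least total cost of a cover by fibres of $\pi_0,\dots,\pi_k$. Cost is monotone and subadditive.

**Lemma 4.** Let $\mathcal E$ be a family of at most $b_k^{88}/2$ subcopies of $B_{k+1}$, and let $Y\subseteq V(B_{k+1})$ have cost $\kappa\le1$. There are a family $\mathcal U$ of subcopies outside $\mathcal E$ and sets $Y_C\subseteq C$, for $C\in\mathcal U$, such that:

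* $|\mathcal U|\alpha(B_k)\ge\alpha(B_{k+1})$;
* $Y_C$ contains $Y\cap C$ and has cost at most $\kappa+b_k^{-1/20}$;
* every edge inside $\bigcup\mathcal U$ that was added in forming $B_{k+1}$ has an end in some $Y_C$. If it has an end in a plain subcopy $C$, that end lies in $Y_C$.

**Proof.** Write $b=b_k$. A cheapest cover of $Y$ uses at most $b_{k+1}^{1/10}\le b^{88}/2$ fibres of $\pi_{k+1}$, which are single vertices. Let $E$ consist of the variables whose cells contain one of these vertices or a member of $\mathcal E$. Apply Lemma 3(c).

In each cell outside $E$, take one bank from each slot, using the true state when there is a choice. Omit the bonus slots of inactive sources. This gives $w(X\setminus E)+w(E)=w(X)$ subcopies, which suffices by (5). The only added edges among them are signal edges from true literals.

Let $Y_C$ consist of $Y\cap C$ and the positions at which the variable of $C$, or its literal if it has one, is hit. The first set has cost at most $\kappa$ in $C$. The second has cost at most $2b^{1/30-1/10}\le b^{-1/20}$. ∎

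Given a set of deleted vertices, call a copy of $B_0$ *good* if it has no deleted vertex. Call a copy of $B_{k+1}$ good if at most $b_k^{88}/2$ of its subcopies are not good. Put
$$\rho_*=b_0^{-14},\qquad \delta_k=b_k^{-13},\qquad \eta_{k+1}=\exp(-b_k^{88}).$$

**Lemma 5.**

(a) A good copy of $B_k$ has a maximum independent set avoiding both the deleted vertices and any given set of cost at most $1/2$.

(b) If the subcopies of $B_{k+1}$ are marked independently with probabilities at most $\delta_k$, then more than $b_k^{88}/2$ are marked with probability at most $\eta_{k+1}$.

(c) If vertices are deleted independently at rate at most $\rho_*$, then for $k\ge1$ a copy of $B_k$ is not good with probability at most $\eta_k\le\delta_k$.

**Proof.** For (a), we allow cost up to $1-\sum_{j<k}b_j^{-1/20}\ge1/2$ and use induction. The base case follows from $h(B_0)>b_0^{1/10}$, and the step is Lemma 4.

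By (1), the probability in (b) is at most $(24/b_k)^{b_k^{88}/2}\le\eta_{k+1}$. Part (c) follows from (b) by induction, starting from $b_0\rho_*=\delta_0$. ∎

## 5. Schemes

Fix $k_0$ sufficiently large in terms of $b_0$. For $k\ge k_0$, let $j(k)$ be the least $j$ with $b_j\ge k^{30}$. Then $j(k)$ is nondecreasing, $j(k)\le k$, and $b_{j(k)}=k^{O(1)}$. Put $\rho_k=(1-1/k)\rho_*$.

A *$k$-scheme* is a coloured graph $H$ partitioned into a pool $P$ and blocks, such that:

* the blocks are induced, pairwise nonadjacent copies of $B_k$;
* for each pool vertex, all its neighbours in blocks have the same image under $\pi_{j(k)}$.

A *fault pattern* consists of a set of faulty blocks and a set of deleted pool vertices. A *$\kappa$-repair* consists of an independent set $T$ of undeleted pool vertices and a family $U$ of non-faulty blocks, such that
$$|T|+|U|\alpha(B_k)\ge\alpha(H)$$
and the neighbours of $T$ in each block of $U$ form a set of cost at most $\kappa$. A repair of a pattern also repairs every smaller pattern.

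Let $\mathrm{fail}(H;\delta,\rho,\kappa)$ be the probability that no $\kappa$-repair exists when blocks are faulty with probability $\delta$ and pool vertices are deleted with probability $\rho$, all independently.

An $n$-vertex $k$-scheme is *strong* if
$$|P|\le n/b_k^2,\qquad \mathrm{fail}(H;\eta_k,\rho_k,1/k)\le\exp\bigl(-\max\{b_{k-1},\,n/b_k^{30}\}\bigr).$$
The graph $B_k$, viewed as one block with an empty pool, is a strong $k$-scheme. The main step lowers the index $k$.

**Proposition 6.** For $k\ge k_0$, if there is a strong $(k+1)$-scheme with $n$ vertices, then there is a strong $k$-scheme with at least $n$ vertices.

## 6. Proof of Proposition 6

Put
$$b=b_k,\qquad \Lambda=\max\{b,\,n/b_{k+1}^{30}\},\qquad \kappa=\frac1{k+1}+b^{-1/20}.$$
Note that $n\ge b^{101}$ and $k=O(\log\log b)$. Asymptotic notation refers to $k\to\infty$ with $b_0$ fixed, and is uniform in $n$.

### Step 1: Subdivide the blocks

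In each block of the given scheme, take all but $b^{93}$ of the plain subcopies as new blocks. Put every other vertex in the pool. By Lemma 3(a) and $j(k)\le j(k+1)$, this gives a $k$-scheme $H$ on the same graph. Its pool satisfies $|P|\le n/b^6$, and $a=\alpha(H)\ge n/4$. Let $N$ be its number of blocks. We claim that
$$\mathrm{fail}(H;\delta_k,\rho_{k+1},\kappa)\le\exp(-\Lambda).\tag{6}$$

Mark a subcopy if it is a faulty new block, or if it lies in the pool and is not good. Declare an old block faulty if more than $b^{88}/2$ of its subcopies are marked. By Lemma 5, these events have probability at most $\eta_{k+1}$. They are independent of each other and of the deletions in the old pool. So the old scheme has a $1/(k+1)$-repair $(T,U)$ with probability at least $1-\exp(-\Lambda)$.

Apply Lemma 4 in each block of $U$, taking $\mathcal E$ to be the marked subcopies and $Y$ the neighbours of $T$. For each selected subcopy $C$ in the new pool, add to $T$ an independent set of size $\alpha(B_k)$ avoiding $Y_C$ and the deletions, using Lemma 5(a). Together with the selected new blocks, this is a $\kappa$-repair. This proves (6).

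Put $p=b_{j(k)}$ and identify $V(B_{j(k)})$ with $\mathbb Z_p$. The *part* of a block vertex is its image under $\pi_{j(k)}$. The *type* of a pool vertex is the pair consisting of its colour and the common part of its block neighbours. If it has no block neighbours, we may choose the part freely.

The plain subcopies moved to the pool supply at least $n/(8b^8)$ such free vertices of each colour. Distributing them evenly, we make each of the $b_0p$ types contain at least $n/b^9$ vertices.

### Step 2: Choose the modes

Put
$$t=\lceil30\log b_{k+1}\rceil,\qquad R=(b_0+1)p,\qquad D=4R^2t,\qquad m=2RD.$$
There is a binary linear code $\tau\mapsto\hat\tau\in\{\pm1\}^D$ on $\{0,1\}^t$, written with signs, such that
$$|\langle\hat\tau,\hat\tau'\rangle|\le D/R\qquad(\tau\ne\tau').\tag{7}$$
Indeed, by Hoeffding's inequality a random linear code fails with probability at most $2^{t+1}\exp(-2t)<1$.

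Let $X=\mathbb Z_m^D$, identified with $\{0,\dots,M-1\}$ by base-$m$ expansion. Then $M\ge b^{100}$ and $\log M=(\log b)^{1+o(1)}$. Define
$$F_e(v,\tau)=v-e\hat\tau\qquad(p\le e<R).$$

Split $[D]$ into $k^{O(1)}$ intervals $J$ of length at most $\log b$. For each $J$ and each $y\in\{\pm1\}^J$, use the test "$\hat\tau|_J=y$". Apply Lemma 3 to these data, with $Z=V(B_k)$ and $W=\lfloor M/b^5\rfloor$. As before, $f=\lfloor M/b^{12}\rfloor$.

A *transcript* is a vector $\sigma=(\sigma_J)_J$ over $\mathbb Z_m$. There are $m^{k^{O(1)}}=b^{o(1)}$ transcripts. Put
$$\mathrm{tr}_\tau(u)=\bigl(\langle u|_J,\hat\tau|_J\rangle\bigr)_J,\qquad \theta(y)=\lfloor y/D\rfloor\bmod p.$$
The function $\theta$ is well defined on $\mathbb Z_m$, because $pD$ divides $m$.

### Step 3: Superimpose the cells

The new graph $G$ has three kinds of vertices.

* For each non-source variable, take the banks of its cell for $H$. These vertices are *unlabelled*.
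* For each source $v$ and each transcript $\sigma$, take a copy of the banks of its cell, with label $(0,v,\sigma)$.
* For each slot number in $\{1,2,3\}$, each $p\le e<R$, each $u\in X$ and each transcript $\sigma$, take a *class* with label $(e,u,\sigma)$. Its type is $(\lfloor e/p\rfloor,\theta(\sum_J\sigma_J))$. It has as many vertices as $P$ has of this type, all with colour $\lfloor e/p\rfloor$.

Distribute the vertices of each class as evenly as possible among the $b$ positions. A vertex labelled $(e,u,\sigma)$ is *$\tau$-live* if $\sigma=\mathrm{tr}_\tau(u)$. Unlabelled vertices are live in every mode.

For each mode $\tau$ and variable $v$, place a copy of the cell of $v$ on its $\tau$-live banks and on the classes labelled
$$\bigl(e,\ v-e\hat\tau,\ \mathrm{tr}_\tau(v-e\hat\tau)\bigr),\qquad p\le e<R.$$
These classes have types $(\lfloor e/p\rfloor,\theta(\langle v,\hat\tau\rangle)-e)$, so every type occurs exactly once in each slot. Identify each class with the pool vertices of its type by a uniformly random bijection. Also permute the $N$ blocks of each bank uniformly at random. Make all these choices independently, over all modes and cells.

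Call the resulting edges *$\tau$-edges*. For each $\tau$, the cells partition the $\tau$-live vertices. The graph $G$ contains the $\tau$-edges for every $\tau$.

Next add the wiring of Section 3. Here $V(x)$ and $V(x,s)$ include the banks for all transcripts, and $V(e,u)$ is the union of the classes whose labels begin with $(e,u)$.

Finally, add *guard edges*. Whenever $\langle u|_J,y\rangle\ne\sigma_J$, join the vertices labelled $(e,u,\sigma)$ to $V(\lambda)$, for every $\lambda\in\mathrm{Lit}(\text{“}\hat\tau|_J=y\text{”})$.

The blocks of $G$ are the blocks in the banks of plain variables. All other vertices form its pool. This is a $k$-scheme: the block neighbours of a class lie in the part given by its type, and those of any other pool vertex lie in one position, by Lemma 3(a).

The number of labelled vertices is at most
$$b^{o(1)}\bigl(M|P|+fb^3n\bigr)\le Mn\,b^{-6+o(1)}\le Wa.\tag{8}$$
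So the pool of $G$ has at most $9Wb^2n+Wa\le10Mn/b^3$ vertices. Writing $n'=|V(G)|$, we obtain $2Mn\le n'\le4Mn$. In particular, the pool has size at most $n'/b^2$.

### Step 4: Bound the independence number

We claim that
$$\alpha(G)\le a\,w(X).\tag{9}$$
Take an independent set $I$ and its assignment.

Suppose first that there are at least $W$ holes. The argument for (3) shows that $I$ has at most $a(w(X)-W)$ unlabelled vertices. Now apply (8).

Otherwise, take $\tau$ and $K$ from Lemma 3(b). The guard edges force every vertex of $I$ to be $\tau$-live. For $v\in K$, the objects $v$ and $(e,v-e\hat\tau)$ are killed, so $I$ misses the entire cell of $v$ in mode $\tau$. Summing (3) over the other cells proves (9).

### Step 5: Control the edges of other modes

**Claim.** Suppose a $\tau'$-edge has two $\tau$-live ends and is not a $\tau$-edge. Then it connects a class to an unlabelled bank of some variable $v$. Its bank end lies in one of the three parts $\theta(\langle v,\hat\tau\rangle)+\{-1,0,1\}$.

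**Proof.** Cell edges between two bank vertices do not depend on the random permutations. Such an edge with $\tau$-live ends is therefore a $\tau$-edge. So our edge has an end in a class. Let $v$ be its cell in mode $\tau'$.

An end labelled $(e,v-e\hat\tau',\sigma)$ is live in both modes. Summing its transcript gives
$$\langle v,\hat\tau\rangle-e\langle\hat\tau',\hat\tau\rangle=\sum_J\sigma_J=\langle v,\hat\tau'\rangle-eD\pmod m.\tag{10}$$

Suppose both ends are labelled, with first entries $e,e'$. These differ, since classes with the same first entry have the same colour. By (10), $m$ divides $(e-e')(D-\langle\hat\tau',\hat\tau\rangle)$. This is impossible, because by (7) that integer is nonzero and has absolute value less than $2RD=m$.

So the other end is in an unlabelled bank. Its part is $\theta(\sum_J\sigma_J)$, by the type of the class. The claim now follows from (10) and $|e\langle\hat\tau',\hat\tau\rangle|<D$. ∎

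### Step 6: Construct a repair

Fix a fault pattern on $G$. Call a copy of $B_k$ in a bank *damaged* if it is a faulty block, or if it lies in the pool and is not good. Put $\gamma=(\rho_{k+1}-\rho_k)/2=b^{-o(1)}$.

A bank is *heavy* if more than $\delta_kN$ of its copies are damaged. A class is heavy if more than a fraction $\rho_k+\gamma$ of it is deleted. Heaviness does not depend on the random wiring.

Call a cell *reliable in mode $\tau$* if the following holds for each of its banks, and for every choice of at most $b^{1/30}$ positions in each class of that bank's slot:

> The associated copy of $H$ has a $\kappa$-repair when its damaged blocks are declared faulty and the vertices in the chosen positions are added to its pool deletions.

Suppose that, in some mode $\tau$, the set $E$ of unreliable cells has size at most $f$. We show that $G$ has a $1/k$-repair.

Apply Lemma 3(c) to $\tau$ and $E$. As in Lemma 4, use the slots of the cells outside $E$, with the banks of the true states, omitting the bonus slots of inactive sources. This selects $w(X)$ copies of $H$. In each, take a $\kappa$-repair that avoids the class vertices in hit positions. Let $T$ be the union of the pool sets of these repairs.

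Among the selected copies there are no conflict edges, no guard edges, and no edges joining a bonus slot to state 0. By Step 5, $T$ is independent.

For each copy $C$ of $B_k$ used by these repairs, let $Y_C$ consist of:

* its neighbours of $T$ along $\tau$-edges;
* the three parts from Step 5;
* the positions at which its variable, or its literal if it has one, is hit.

Since $p\ge k^{30}$, the cost of $Y_C$ is at most
$$\kappa+3p^{-1/10}+b^{-1/20}\le\frac1{k+1}+\frac3{k^3}+2b^{-1/20}\le\frac1k.$$

Each used copy $C$ in a machine cell is good. By Lemma 5(a), it has an independent set of size $\alpha(B_k)$ avoiding $Y_C$ and the deletions. Add these sets to $T$.

The enlarged set is independent: it avoids the hit end of every signal edge from a true literal, and the bank end of every edge described in Step 5. Its neighbours in each used plain block $C$ lie in $Y_C$. Together with those blocks, it has total value at least $a\,w(X)$. By (9), it is a $1/k$-repair.

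### Step 7: Estimate the failure probability

Take a random fault pattern with parameters $\eta_k,\rho_k$, independently of the random wiring.

By Lemma 5(c) and (1), a bank is heavy with probability at most $(3\eta_k/\delta_k)^{\delta_kN}$. By Hoeffding's inequality, a class is heavy with probability at most $\exp(-2\gamma^2n/b^9)$. Since $N\ge n/(2b)$, both bounds are at most $\exp(-n/b^{15})$.

There are at most $Mb$ banks and classes, and they are heavy independently. Using (1), $M/f\le2b^{12}$ and $n\ge b^{101}$, we get
$$\Pr(\text{more than }f/2\text{ are heavy})\le\exp\bigl(-fn/(4b^{15})\bigr).\tag{11}$$

Now fix a fault pattern with at most $f/2$ heavy banks and classes. Only the wiring remains random. In any mode, at most $f/2$ cells contain a heavy bank or class. Call the other cells *light*.

Consider a bank of a light cell and a fixed choice of positions. The extra deletions occupy a fraction at most $2b^{1/30-1}\le\gamma$ of each class. The induced fault pattern on $H$ therefore consists of independent uniformly random subsets of prescribed sizes: a fraction at most $\delta_k$ of the blocks, and a fraction at most $\rho_{k+1}$ of each type.

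A binomial variable is at least the floor of its mean with probability at least $1/2$. So, with probability at least $2^{-R}$, the random pattern in (6) has at least the prescribed size in all these $b_0p+1\le R$ sets. Conditional on their sizes, its subsets are uniform and independent. By monotonicity, our pattern has no $\kappa$-repair with probability at most $2^R\exp(-\Lambda)$.

A union bound over banks and choices of positions shows that a light cell is unreliable with probability at most
$$9(b+1)^{Rb^{1/30}}\,2^R\exp(-\Lambda)\le\exp(-\Lambda/2),$$
where we used $\Lambda\ge b$.

These events are independent over all cells **and all modes**. By (1), a given mode has more than $f/2$ unreliable light cells with probability at most $\exp(-f\Lambda/8)$. The probability that this happens in every mode is at most
$$\exp(-2^tf\Lambda/8)\le\exp(-fn/8).\tag{12}$$

Combine Step 6 with (11) and (12), and use $fn\ge n'/(8b^{12})$. Averaging over the wiring gives
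$$\mathbb E\,\mathrm{fail}(G;\eta_k,\rho_k,1/k)\le2\exp\bigl(-n'/(32b^{27})\bigr)\le\exp(-n'/b^{30}).$$
Fix a wiring that attains this bound. Since $n'/b^{30}\ge b_{k-1}$, the resulting $k$-scheme is strong. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Take any $k_1>k_0$. Start with the strong $k_1$-scheme $B_{k_1}$ and apply Proposition 6 repeatedly. This gives a strong $k_0$-scheme $G$ with $n\ge b_{k_1}$ vertices. It is $b_0$-colourable. Its blocks and (4) give
$$\alpha(G)\ge(1-b_{k_0}^{-2})(1/2-\varepsilon/2)n\ge(1/2-\varepsilon)n.$$

Let $S$ meet every maximum independent set. Consider a fault pattern in which every pool vertex of $S$ is deleted and every block meeting $S$ is faulty. This pattern has no $1/k_0$-repair, since Lemma 5(a) would extend such a repair to a maximum independent set disjoint from $S$.

Put $\zeta=\min\{\eta_{k_0},\rho_{k_0}\}$. A random pattern has this form with probability at least $\zeta^{|S|}$. Hence $\zeta^{|S|}\le\exp(-n/b_{k_0}^{30})$, and so
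$$|S|\ge\frac{n}{b_{k_0}^{30}\ln(1/\zeta)}.$$
The denominator depends only on $\varepsilon$, while $n\to\infty$ as $k_1\to\infty$. ∎

**Proof of Corollary 2.** Take the graphs of Theorem 1 with $\varepsilon=1/4$, and choose $d$ with $2^{-d}<c/2$. Replace each vertex by a clique of size $d$ and each edge by a complete bipartite graph. The independence number is unchanged, so the independence ratio is at least $1/(4d)$.

With probability $1-\exp(-\Omega(n))$, a uniformly random subset misses fewer than $cn$ of the cliques. The original graph has a maximum independent set avoiding the corresponding vertices. Choose one retained vertex from each of its cliques. ∎

## 8. The monotone hat game

In this game, each of $t$ players receives an independent uniform point of $\{0,1\}^n$ and sees only the other players' points. Each names an increasing family of measure $1/2$. They win if every player's point lies in her family. Let $p_{\rm monotone}(t)$ be the limit of the optimal success probability as $n\to\infty$. Conjecture 2.2 of [2], another strengthening of Levine's conjecture, asserts that this tends to zero as $t\to\infty$.

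**Proposition 7.** For every $t$, we have $p_{\rm monotone}(t)=1/2$.

**Proof.** The upper bound is immediate. For the lower bound we use a tribes construction. Fix $0<\lambda<\ln2$, and divide each player's coordinates into $\lfloor\lambda2^{kt}\rfloor$ numbered groups of size $k$.

Let $J_i$ be the set of indices whose groups are all ones for every player other than $i$. As $k\to\infty$, we have $|J_i|/2^k\to\lambda$ in probability. The increasing family "some group indexed by $J_i$ is all ones" therefore has measure tending in probability to $1-\exp(-\lambda)<1/2$. Whenever its measure is at most $1/2$, player $i$ enlarges it to an increasing family of measure $1/2$ and names that family.

Apart from an event of probability $o(1)$, the players win whenever some index is all ones for everybody. The probability of this tends to $1-\exp(-\lambda)$. Let $\lambda\uparrow\ln2$. ∎
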